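\documentclass[10pt]{amsart}
\usepackage{amssymb,latexsym}
\usepackage{amsfonts}

\DeclareMathOperator{\trace}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Stab}{Stab}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bi}{{\bar\imath}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cG}{\mathcal{G}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}

\numberwithin{equation}{section}

\begin{document}

\title[Nonexistence for the fractional Yamabe problem]{Hyperbolic manifolds on which the fractional\\ Yamabe problem has no solution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

{\bf Abstract.}\ \ For every $\gamma\in(0,n/2)$ other than $\gamma=1$, we construct a convex cocompact hyperbolic $(n+1)$-manifold whose conformal infinity carries no metric of constant fractional curvature $Q_\gamma$. When $\gamma\in(0,1)$, such a metric is known to exist if the limit set has dimension less than $n/2+\gamma$. Our examples show that this threshold is sharp for all $n\geq2$, and they persist under perturbations of the metric. The main tool is that many small handles subtract a prescribed nonnegative kernel from the conformal fractional Laplacian.

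\section{Introduction and statement of results}

Let $(M^n,\hat h)$ be a closed Riemannian manifold, $n\geq3$. The Yamabe problem asks for a constant $c$ and a positive solution of
$$
-\Delta_{\hat h}u+\frac{n-2}{4(n-1)}R_{\hat h}u=c\,u^{\frac{n+2}{n-2}}\quad\hbox{on } M.
$$
After the work of H. Yamabe, N. Trudinger \cite{T}, T. Aubin \cite{Au} and R. Schoen \cite{Sc}, one knows that a solution always exists. The only serious difficulty is bubbling, and it does not arise if the Yamabe constant is negative.

The same question makes sense for operators of other orders. Let $(X^{n+1},g^+)$, $n\geq2$, be an asymptotically hyperbolic manifold with conformal infinity $(M^n,[\hat h])$. A representative $\hat h$ determines a defining function $\rho$ near $M$ for which
$$
g^+=\rho^{-2}(d\rho^2+h_\rho),\qquad h_\rho=\hat h+h^{(1)}\rho+O(\rho^2).
$$
Given $\gamma\in(0,n/2)$, we write throughout
$$
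s=\frac n2+\gamma,\qquad a=\frac n2-\gamma,\qquad p=\frac sa,\qquad L=-\Delta_{g^+}-as .
$$
We call $X$ \emph{regular} if $as=n^2/4-\gamma^2$ is not an $L^2$ eigenvalue of $-\Delta_{g^+}$. The scattering operator of C.R. Graham and M. Zworski \cite{G-Z} is obtained by solving
\begin{equation}\label{poisson}
LU_f=0,\qquad U_f=\rho^aF+\rho^sG,\qquad F,G\in\mathcal C^\infty(\overline X),\quad F|_M=f,
\end{equation}
and the conformal fractional Laplacian is
$$
P_\gamma f=d_\gamma G|_M,\qquad d_\gamma=2^{2\gamma}\frac{\Gamma(\gamma)}{\Gamma(-\gamma)}.
$$
For integer $\gamma$ one takes a limit and finds the GJMS operator. Thus $P_1$ is the conformal Laplacian and $P_2$ is the Paneitz operator if $g^+$ is Einstein. The fractional curvature of $\hat h$ is $Q_\gamma=P_\gamma1$. Under the change $\hat h\mapsto u^{2/a}\hat h$ the operator $P_\gamma$ becomes $u^{-p}P_\gamma u$. Hence the new metric has constant fractional curvature $c$ exactly when
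\begin{equation}\label{yamabe}
P_\gamma u=c\,u^{p}\quad\hbox{on }M.
\end{equation}
To find $c\in\R$ and $u>0$ satisfying \eqref{yamabe} is the fractional Yamabe problem \cite{G-M-S,G-Q}.

For $\gamma\in(0,1)$, the variational theory was started by M.d.M. Gonz\'alez and J. Qing \cite{G-Q} from the extension formula of \cite{C-G}. Y. Fang and M.d.M. Gonz\'alez \cite{F-G} described the bubbling of nonnegative Palais-Smale sequences, and further existence theorems were obtained in \cite{G-W,K-M-W,M-N}. To state the problem one only needs $X$ to be regular, and this is the hypothesis on the spectrum made in \cite{F-G}. However, J. Case \cite{Ca} noticed that the energy of the extension is bounded below only under the stronger condition
\begin{equation}\label{spectral}
\lambda_1(-\Delta_{g^+})>\frac{n^2}{4}-\gamma^2,
\end{equation}
where $\lambda_1$ is the bottom of the spectrum. The existence theorems just mentioned all depend on \eqref{spectral}. On the other hand, the equation \eqref{yamabe} lives on $M$, and the $\gamma$-Yamabe constant
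$$
\Lambda_\gamma(M,[\hat h])=\inf_{u>0}\ \|u\|_{L^{p+1}}^{-2}\int_MuP_\gamma u\,d\sigma_{\hat h}
$$
is finite without \eqref{spectral}. So one may ask whether \eqref{spectral} belongs to the problem or only to the method, and whether the fractional Yamabe problem, like the classical one, can always be solved.

We answer this within the most rigid class of fillings. Let $X=\Gamma\backslash\HH^{n+1}$ be a convex cocompact hyperbolic manifold of infinite volume. Its conformal infinity is $M=\Gamma\backslash\Omega$, where $\Omega\subset\mathbb S^n$ is the domain of discontinuity. Let $\delta(X)$ be the Hausdorff dimension of the limit set, which is also the critical exponent of the Poincar\'e series. By D. Sullivan \cite{Su}, $\lambda_1=n^2/4$ if $\delta\leq n/2$, while for $\delta>n/2$ one has $\lambda_1=\delta(n-\delta)$ and this is an eigenvalue. Therefore \eqref{spectral} means that $\delta(X)<n/2+\gamma$. The following result of M. Mayer and C.B. Ndiaye applies to all these manifolds.

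\begin{proposition}\label{known}\cite{M-N}
Let $n\geq2$ and $\gamma\in(0,1)$. If $X^{n+1}$ is Poincar\'e-Einstein, satisfies \eqref{spectral}, and has locally conformally flat conformal infinity, then \eqref{yamabe} has a positive solution for some $c$.
\end{proposition}

Our main result is that solvability ends exactly there, and that $\gamma=1$ is the only subcritical order for which the problem always has a solution.

\begin{theorem}\label{main}
Let $n\geq2$, $\gamma\in(0,n/2)$, $\gamma\neq1$, and $\varepsilon>0$. There is a convex cocompact hyperbolic manifold $X^{n+1}$, with connected conformal infinity $(M,[\hat h])$, such that
\begin{itemize}
\item[(1)] $X$ is regular;
\item[(2)] $[\hat h]$ contains a metric with $Q_\gamma<0$ everywhere;
\item[(3)] $[\hat h]$ contains no metric with constant $Q_\gamma$; in fact, for every $c\in\R$, the only nonnegative weak solution $u\in H^\gamma(M)$ of \eqref{yamabe} is $u=0$;
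\item[(4)] if $\gamma<1$, then $\frac n2+\gamma<\delta(X)<\frac n2+\gamma+\varepsilon$;
\item[(5)] if $\gamma>1$, then $X$ is a classical Schottky manifold and $\delta(X)<\frac n2+\varepsilon$.
\end{itemize}
\end{theorem}

The range $\gamma\in(0,1)$ is our main concern. There, every hyperbolic manifold outside the scope of Proposition \ref{known} gives rise to an open set of counterexamples.

\begin{theorem}\label{second}
Let $n\geq2$, $\gamma\in(0,1)$ and $\varepsilon>0$. Let $X_0^{n+1}$ be any convex cocompact hyperbolic manifold of infinite volume for which \eqref{spectral} fails. By attaching $1$-handles to a finite cover of $X_0$, one can obtain a convex cocompact hyperbolic manifold $(X,g^+)$ with connected conformal infinity which satisfies {\rm(1)--(3)} and $\delta(X_0)\leq\delta(X)<\delta(X_0)+\varepsilon$.

Moreover, {\rm(1)--(3)} hold for every asymptotically hyperbolic metric $\tilde g^+$ on $X$ with $\trace h^{(1)}=0$ such that $\rho^2\tilde g^+$ is sufficiently close to $\rho^2g^+$ in $\mathcal C^\infty(\overline X)$.
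\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] By {\rm(2)}, the examples have $-\infty<\Lambda_\gamma(M,[\hat h])<0$. So, without \eqref{spectral}, the Aubin type condition $-\infty<\Lambda_\gamma(M,[\hat h])<\Lambda_\gamma(\mathbb S^n)$ of \cite{G-Q} does not imply existence. What is lost is positivity, not compactness. We make no claim about conformal infinities with $\Lambda_\gamma>0$.
\item[(ii)] The failure of \eqref{spectral} is not by itself an obstruction. If $\Sigma^n$ is a closed hyperbolic manifold, then $dt^2+\cosh^2t\,g_\Sigma$ has $\delta=n-1$, and $g_\Sigma$ has constant $Q_\gamma$ whenever this filling is regular.
\item[(iii)] For $\gamma=2$ and $n\geq5$ we obtain a locally conformally flat structure on a connected sum of copies of $\mathbb S^1\times\mathbb S^{n-1}$ with no metric of constant $Q$-curvature.
\end{itemize}
\end{remark}

The proof has three parts. First, if $P_\gamma$ violates the pointwise minimum principle, we find a kernel $W\geq0$ for which the Yamabe equation of $P_\gamma-W$ has no nonnegative solution except zero. The uniqueness argument used here is modeled on that of H. Brezis and L. Oswald \cite{B-O}. Second, we realize $P_\gamma-W$ as a limit of the operators of hyperbolic manifolds with many small handles. The size of the handles is the capacitary one of D. Cioranescu and F. Murat \cite{C-M}. For the Laplacian it is known that many thin tubes produce a nonlocal term; see L. Boutet de Monvel and E. Khruslov \cite{B-K}, and P. Exner and A. Khrabustovskyi \cite{E-K}, who prescribe the kernel. Here the metric has to remain hyperbolic, and we must control solutions of a critical equation with no energy bound. Third, we show that the minimum principle does fail. For $\gamma>1$ this already happens on the round sphere. For $\gamma<1$ and $\delta\geq n/2+\gamma$ we use residual finiteness.

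\vskip 0.1in
Section 2 collects the linear facts we need and treats the operator $P_\gamma-W$. The handles are constructed and analyzed in section 3. In section 4 we prove Theorems \ref{main} and \ref{second}. The Appendix contains a boundary regularity lemma and a lemma on the possible values of $\delta$.

\section{Preliminary Results}

From now on $X=\Gamma\backslash\HH^{n+1}$ is convex cocompact, $M$ may be disconnected, and $P=P_\gamma$. When $\gamma\notin\mathbb N$, any mention of $P$ presupposes that $X$ is regular. We write $\la\cdot,\cdot\ra$ for $L^2$ pairings, and $|x-\xi|$ also for the distance on $M$ or $\overline X$.

By \cite{G-Z}, $P$ is a self-adjoint classical pseudo-differential operator with the principal symbol of $(-\Delta_{\hat h})^\gamma$. In particular
\begin{equation}\label{garding}
\la Pu,u\ra\geq C^{-1}\|u\|_{H^\gamma}^2-C\|u\|_{L^2}^2 .
\end{equation}
Recall that $H^\gamma\subset L^{p+1}$. Let $\Pi$ be the projection onto $\ker P$ and let $\cG=(P+\Pi)^{-1}$. The kernel of $\cG$ is asymptotic at the diagonal to $\kappa^{-1}|x-\xi|^{-2a}$, where $\kappa>0$ is defined by $(-\Delta)^\gamma|x|^{-2a}=\kappa\delta_0$ on $\R^n$. It satisfies
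\begin{equation}\label{green}
\cG(x,\xi)\geq-C,\qquad|\nabla^j_\xi\cG(x,\xi)|\leq C_j|x-\xi|^{-2a-j}.
\end{equation}
Thus $\cG$ maps bounded sets of measures to precompact subsets of $L^1$. A distribution $Pu\geq0$ is a measure of mass $\la u,P1\ra$, and $u=\cG(Pu+\Pi u)$. It follows that
\begin{equation}\label{cone}
\Big\{u\geq0:\ \int_Mu=1,\ Pu\geq0\Big\}\quad\hbox{is compact in }L^1(M).
\end{equation}

We identify a continuous symmetric function $W\geq0$ on $M\times M$ with the integral operator it defines.

\begin{definition}\label{obstructed}
The operator $P-W$ is \emph{obstructed} if
\begin{itemize}
\item[(a)] no nonzero $u\geq0$ in $L^1(M)$ satisfies $(P-W)u\geq0$; and
\item[(b)] no nonzero $u\geq0$ in $H^\gamma(M)$ satisfies $(P-W)u=-\lambda u^p$ with $\lambda>0$.
\end{itemize}
\end{definition}

This property is preserved by the change $\hat h\mapsto w^{2/a}\hat h$, if $W(x,x')$ is multiplied by $w(x)^{-p}w(x')^{-p}$.

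\begin{lemma}\label{reduction}
If $P$ is obstructed, then {\rm(2)} and {\rm(3)} of Theorem \ref{main} hold.
\end{lemma}

\begin{proof}
Statement (3) is immediate. If (2) fails, the subspace $\{(w,-Pw):w\in\mathcal C^\infty(M)\}$ of $\mathcal C(M)^2$ misses the open cone of pairs of positive functions. The Hahn-Banach theorem gives nonnegative measures $\mu,u$, not both zero, with $Pu=\mu$. Then $u\neq0$ and $u=\cG(\mu+\Pi u)\in L^1$, against (a).
\end{proof}

\begin{definition}
$P$ \emph{violates the minimum principle} if there are a smooth $v\geq0$ and a point $x_0$ with $v(x_0)=0$ and $Pv(x_0)>0$.
\end{definition}

\begin{proposition}\label{model}
Suppose that $P$ violates the minimum principle, and let $O\subset M$ be open and of full measure. Then $P-W$ is obstructed for some $W$ with compact support in $O\times O$. Moreover, $W\not\equiv0$ on each component of $M\times M$.
\end{proposition}

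\begin{proof}
After adding a small function to $v$, we may assume that $v$ vanishes only at $x_0$. For large $t$, set
$$
v_t=tv-1,\qquad w_t=t^{-p}\big(Pv_t+|v_t|^{p-1}v_t\big).
$$
Near $x_0$ we have $t^pw_t\geq t/C-C$, and elsewhere $t^pw_t\geq t^p/C-Ct$. Hence $w_t>0$ on $M$, although $v_t$ changes sign. Also $w_t\to v^p$ uniformly, and $\tau_t:=t^p/\la w_t,v_t\ra\to+\infty$. Put $W_t=\tau_t\,w_t\otimes w_t$, so that
\begin{equation}\label{nodal}
(P-W_t)v_t=-|v_t|^{p-1}v_t .
\end{equation}
We show that $P-W_t$ is obstructed for large $t$, and then cut $W_t$ off. Limits are taken along subsequences.\\

{\bf Step 1.} Property (a) holds for large $t$.

Otherwise there are $u_t\geq0$ with $\int u_t=1$ and $Pu_t\geq\tau_t\la w_t,u_t\ra w_t$. Integration gives $\la w_t,u_t\ra\leq C/\tau_t$. By \eqref{cone}, $u_t\to u$ in $L^1$, where $u\geq0$, $\int u=1$ and $\int v^pu=0$. This is impossible.\\

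{\bf Step 2.} If (b) fails as $t\to\infty$, then the solutions are large.

Let $u_t\geq0$, $\|u_t\|_{L^2}=1$, and $\lambda_t>0$ satisfy
$$
Pu_t+\lambda_tu_t^p=m_tw_t,\qquad m_t=\tau_t\la w_t,u_t\ra .
$$
Testing with $u_t$, we get
\begin{equation}\label{energy}
\la Pu_t,u_t\ra+\lambda_t\int u_t^{p+1}=m_t\la w_t,u_t\ra .
\end{equation}
If $m_t$ stayed bounded, then by \eqref{garding} $u_t$ would converge in $L^2$ to a nonzero $u\geq0$ with $\int v^pu=\lim m_t/\tau_t=0$. So $m_t\to\infty$.

Set $\beta_t=(\lambda_t/m_t)^{1/p}$ and $\omega_t=\beta_tu_t$. Then $\omega_t^p=w_t-Pu_t/m_t\to v^p$ as distributions. From \eqref{energy} and \eqref{garding},
$$
\int\omega_t^{p+1}\leq\la w_t,\omega_t\ra+\frac{C}{m_t}\|\omega_t\|_{L^2}.
$$
Thus $\omega_t$ is bounded in $L^{p+1}$, and
$$
\int|\omega_t-v|^{p+1}\leq\int(\omega_t^p-v^p)(\omega_t-v)=\int\omega_t^{p+1}-\la v^p,\omega_t\ra-\la\omega_t^p-v^p,v\ra\leq o(1).
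$$
Consequently $\beta_t\to\|v\|_{L^2}$ and $\lambda_t\to\infty$. The function $\bar u_t=\lambda_t^{1/(p-1)}u_t$ solves the same equation \eqref{nodal} as $v_t$, and $\bar u_t\to\infty$ almost everywhere. Clearly $|v_t|\to\infty$ almost everywhere too.\\

{\bf Step 3.} Large solutions are unique up to sign.

Let $z$ be either $\bar u_t$ or $v_t$. The form $A_z=P+|z|^{p-1}$ is positive definite on $H^\gamma$ for large $t$. Indeed, by \eqref{garding}, functions $\phi_t$ with $\|\phi_t\|_{L^2}=1$ and $\la A_z\phi_t,\phi_t\ra\leq0$ would converge in $L^2$ and satisfy $\int|z|^{p-1}\phi_t^2\leq C$. This contradicts Fatou's lemma.

Since $A_zz=\tau_t\la w_t,z\ra w_t$, we have $\la A_zz,z\ra=\tau_t\la w_t,z\ra^2>0$. The Cauchy-Schwarz inequality for $A_z$ then yields
$$
\tau_t\la w_t,\phi\ra^2<\la A_z\phi,\phi\ra\quad\hbox{for }\phi\notin\R z .
$$
Take as $\phi$ the other solution. It is not a multiple of $z$, because exactly one of the two changes sign. The left side equals $\la A_\phi\phi,\phi\ra$, so $\int(|z|^{p-1}-|\phi|^{p-1})\phi^2>0$. Exchanging the roles and adding,
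$$
\int(|z|^{p-1}-|\phi|^{p-1})(\phi^2-z^2)>0 .
$$
But the integrand is nonpositive. Hence (b) holds for large $t$.\\

{\bf Step 4.} Cutting off.

Fix such a $t$. Let $\theta_j\in\mathcal C_c(O)$, $0\leq\theta_j\leq1$, increase to $1$ on $O$, and put $W^j=(\theta_j\otimes\theta_j)W_t$. If (a) failed for infinitely many $W^j$, it would fail for $W_t$ by \eqref{cone}. If (b) failed for infinitely many $W^j$, the solutions with $\|u_j\|_{L^2}=1$ would satisfy $\la Pu_j,u_j\ra+\lambda_j\int u_j^{p+1}\leq C$. So $u_j$ would be bounded in $H^\gamma$ and $\lambda_j$ bounded. A weak limit would be a nonzero $u\geq0$ with $(P-W_t)u=-\lambda u^p$, $\lambda\geq0$, which we have excluded. Thus $W=W^j$ works for large $j$.
\end{proof}

Next we recall the linear theory on $X$. We use the half-space model, with points $z=(x,y)\in\R^n\times[0,\infty)$. Where $\hat h=|dx|^2$ in such a chart, we may take $\rho=y$. For $\gamma\in\mathbb N$ one has $P=(-\Delta)^\gamma$ there. For $\gamma\notin\mathbb N$, the solution of \eqref{poisson} on $\HH^{n+1}$ is
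$$
U^0_f=\frac1b\int_{\R^n}\mathcal P_\xi\,f(\xi)\,d\xi,\qquad\mathcal P_\xi(z)=\frac{y^s}{|z-\xi|^{2s}},\qquad b=\int_{\R^n}\frac{dx}{(1+|x|^2)^{s}}.
$$
We write $[Z]_t=\sup\rho^{-t}|Z|$. Note that $[Z]_s<\infty$ implies $Z\in L^2(X)$.

\begin{proposition}\label{linear}\cite{M-M,G-Z,P-P}
Let $\gamma\notin\mathbb N$.
\begin{itemize}
\item[(i)] $L$ is self-adjoint and Fredholm on $L^2(X)$. For $s<t\leq s+1$ and $Z\in L^2(X)$,
$$
[Z]_s\leq C\big(\|Z\|_{L^2}+[LZ]_t\big).
$$
\item[(ii)] If $X$ is regular, \eqref{poisson} has a unique solution $U_f$ for which $F$ and $G$ have even Taylor series in $\rho$. The series of $F$ is determined locally by $f$, and
$$
|U_f(z)|\leq C\rho(z)^s\int_M|f(\xi)|\,|z-\xi|^{-2s}\,d\sigma_{\hat h}(\xi).
$$
In a chart where $\hat h=|dx|^2$, the operator $P-(-\Delta)^\gamma$ has a smooth kernel.
\end{itemize}
\end{proposition}

The estimate in (i) comes from the maximum principle in a thin collar, where $L$ is coercive and $L(\rho^s-\rho^t)\geq\rho^t/C$. For the one in (ii), take $f$ supported in a chart and a cutoff $\chi$ equal to $1$ near $\supp f$. Then $U_f=\chi U_f^0-L^{-1}[L,\chi]U^0_f$. Here and below we use that $[L,\chi]$ gains a factor $\rho$, because $|\nabla\chi|_{g^+}$ and $\Delta_{g^+}\chi$ are $O(\rho)$.

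\section{The Handle Argument}

In this section we attach handles to $X$ according to a given kernel $W$, and show that the new manifold inherits the obstruction of $P-W$.

Let $O\subset(0,1)^n$ be an open subset of $\Omega$ such that $O\times[0,\tau)$ embeds in $\overline X$, with $\hat h=|dx|^2$ and $\rho=y$ there. Let $W\not\equiv0$ be supported in $K\times K$, where $K\subset O$ is compact. Fix a neighborhood $\mathcal N$ of $K$ in $\overline X$, and a cutoff $0\leq\chi\leq1$ which is compactly supported in $O\times[0,\tau)$ and equals $1$ near $\overline{\mathcal N}$. The integer $k$ is always large, constants do not depend on it, and $o(1)$ refers to $k\to\infty$.

Set $\ell=k^{-2}$. The index $i$ runs over the pairs $(\alpha,\beta)$ of distinct elements of $\{0,\dots,k-1\}^n$ with $W(\alpha/k,\beta/k)>0$, and $\bi=(\beta,\alpha)$. Define centers and radii by
\begin{equation}\label{radii}
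z_i=\frac\alpha k+\frac\beta{k^2},\qquad\kappa\,r_i^{2a}=W\Big(\frac\alpha k,\frac\beta k\Big)\,\ell^n .
\end{equation}
The $z_i$ are distinct points of $\ell\mathbb Z^n$, and $r_i=r_\bi$. Since $2a<n$, the largest radius $r$ is $o(\ell)$. Let $B_i^+\subset\mathcal N$ be the half-ball with center $z_i$ and radius $r_i$, and let $D_i$ be its flat face. With $J$ the reflection in the first coordinate, put
$$
h_i(z)=z_i+r_i^2\,\frac{J(z-z_\bi)}{|z-z_\bi|^2},\qquad|h_i'(z)|=\frac{r_i^2}{|z-z_\bi|^2}.
$$
This isometry of $\HH^{n+1}$ maps the exterior of $B_\bi^+$ onto $B_i^+$, and $h_\bi=h_i^{-1}$. The $h_i$ generate a classical Schottky group $H$, and $y\circ h=|h'|\,y$ for $h\in H$. Let $H_i$ be the set of reduced words which begin on the left with $h_i$.

Remove the $B_i^+$ from $X$ and glue the hemispheres by the maps $h_i$. By Klein's combination theorem \cite{Ma}, the result is the convex cocompact manifold
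$$
X_k=(\Gamma*H)\backslash\HH^{n+1}.
$$
Let $M_k$ be its conformal infinity and $P_k$ its operator. We regard $P_k$ as a map from densities of weight $a$ to densities of weight $s$, and express these in the metric $\hat h$ on $M^\circ=M\setminus\bigcup D_i$. A smooth density of weight $t$ on $M_k$ is then a function on $M^\circ$ which continues smoothly across the spheres by the rule $u=|h_i'|^t\,u\circ h_i$.

\begin{lemma}\label{schottky}
Let $t>n/2$, and let $z$ lie outside all the $B_i^+$. Then
\begin{equation}\label{sum1}
\sum_{h\neq1}|h'(z)|^t\leq2\sigma_t(z),\qquad\sigma_t(z):=\sum_i\Big(\frac{r_i}{|z-z_i|}\Big)^{2t}\leq2,
\end{equation}
and the words of length at least two contribute $o(1)\sigma_t(z)$. Also
\begin{equation}\label{sum2}
\sum_{h\in H_i}|h'(z)|^t\leq2r_i^{2t}\max_j|z-z_j|^{-2t}.
\end{equation}
Finally, $\delta(X)\leq\delta(X_k)\leq\max\{\delta(X),n/2\}+o(1)$.
\end{lemma}

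\begin{proof}
For $j\neq\bi$ we have $|h_i'|\leq(2r_i/|z_j-z_\bi|)^2$ on $B_j^+$. Moreover
\begin{equation}\label{q}
q:=\max_l\sum_{j\neq l}\Big(\frac{2r}{|z_j-z_l|}\Big)^{2t}\leq C\Big(\frac r\ell\Big)^{2t}=o(1).
\end{equation}
By the chain rule and induction, the words of length $m$ contribute at most $q^{m-1}\sigma_t(z)$ to \eqref{sum1}, and at most $q^{m-1}r_i^{2t}\max_j|z-z_j|^{-2t}$ to \eqref{sum2}. Separating the center nearest to $z$ gives $\sigma_t\leq1+q$.

Now let $t>\max\{\delta(X),n/2\}$, and measure derivatives in the round metric. Choose a compact neighborhood $K'\subset O$ of $K$ and $x_1\in K'\setminus K$. Set $K''=\{x_1\}\cup(\mathbb S^n\setminus O)$. Nontrivial elements of $\Gamma$ map $K'$ into $K''$, and nontrivial elements of $H$ map $K''$ into $K'$. The sum $\sum_{g\in\Gamma}|g'|^t$ is bounded on $K'$, while $\sum_{h\neq1}|h'|^t\leq C\sum r_i^{2t}=o(1)$ on $K''$. So $\sum_{g\in\Gamma*H}|g'(x_1)|^t$ is dominated by a convergent geometric series. As $|g'|\geq e^{-\dist(o,go)}$, with $o$ the center of the ball model, we get $\delta(X_k)\leq t$. The lower bound holds because $\Gamma\subset\Gamma*H$.
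\end{proof}

For $\gamma\notin\mathbb N$ we solve equations on $X_k$ by the method of images. Consider the Banach spaces of functions on $X$
$$
\mathcal R=\{R:[R]_{s+1}<\infty,\ R=0\hbox{ on }\mathcal N\},\qquad\mathcal Z=\{Z:[Z]_s<\infty,\ LZ\in\mathcal R\},
$$
with $\|Z\|=[Z]_s+[LZ]_{s+1}$. By Proposition \ref{linear}, $L:\mathcal Z\to\mathcal R$ has kernel $\mathcal E=\ker_{L^2}L$ and range $\mathcal R\cap\mathcal E^\perp$. A nonzero element of $\mathcal E$ does not vanish on any open set, so this operator is Fredholm of index zero. Outside the half-balls, define
\begin{equation}\label{images}
E_kZ=Z+\chi\sum_{h\neq1}Z\circ h,\qquad T_kZ=[L,\chi]\sum_{h\neq1}Z\circ h .
\end{equation}
Finally, set $\varepsilon_k=\sum r_i^{2s}$, which is $o(1)$.

\begin{lemma}\label{imagelemma}
For $Z\in\mathcal Z$, $E_kZ$ is a function on $X_k$ with
$$
[E_kZ]_s\leq C[Z]_s,\qquad LE_kZ=(L+T_k)Z .
$$
The operator $T_k:\mathcal Z\to\mathcal R$ has norm at most $C\varepsilon_k$. If $L+T_k$ is onto, then $X_k$ is regular. In particular, if $X$ is regular, then so is $X_k$, and $(L+T_k)^{-1}$ is uniformly bounded.
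\end{lemma}

\begin{proof}
We have $|Z\circ h|\leq[Z]_s|h'|^sy^s$, so the series converges and the first bound follows from \eqref{sum1}. Each term $Z\circ h$ with $h\neq1$ is annihilated by $L$. Near the hemispheres $E_kZ=\sum_{h\in H}Z\circ h$, which is invariant under the gluing maps. Near $\supp\nabla\chi$ the series is at most $C\varepsilon_k[Z]_sy^s$, and so is its hyperbolic gradient, by interior estimates. This gives the bound on $T_k$.

If $L+T_k$ is onto, each $R\in\mathcal R$ is the image under $L$ of an $L^2$ function on $X_k$. An element of $\ker_{L^2(X_k)}L$ is then orthogonal to $\mathcal R$. So it vanishes on an open set, and hence everywhere.
\end{proof}

\begin{proposition}\label{homog}
Assume that $\gamma\in\mathbb N$ or that $X$ is regular. If $P-W$ is obstructed on $M$, then $P_k$ is obstructed on $M_k$ for all large $k$.
\end{proposition}

\begin{proof}
Suppose not. Along a subsequence there are nonzero $u_k\geq0$ on $M_k$ such that one of the following holds for all $k$:
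\begin{itemize}
\item[(a)] $u_k\in L^1$ and $P_ku_k\geq0$;
\item[(b)] $u_k\in H^\gamma$ and $P_ku_k=-\lambda_ku_k^p$, with $\lambda_k>0$.
\end{itemize}
We shall pass to the limit and contradict Definition \ref{obstructed}. We often use that $r_i^{2a}\leq C\ell^n$, and the elementary estimates
\begin{gather}
\sum_ir_i^{2a}|x-z_i|^{-2a}\leq C\quad\hbox{for }x\in M^\circ,\label{lattice}\\
\int_M(t+|\xi-z|)^{-2s}|\xi-x|^{-2a}\,d\sigma_{\hat h}(\xi)\leq Ct^{-2\gamma}(t+|x-z|)^{-2a}\quad\hbox{for }0<t<1.\label{conv}
\end{gather}

{\bf Step 1.} Test functions on $M_k$.

Fix a smooth radial $\eta$ on $\R^n$ with $0\leq\eta\leq1$, $\eta=1$ for $|x|\leq1$ and $\eta=0$ for $|x|\geq2$. Set
$$
\varrho_i=\frac{4r_i^2}{\ell}=o(r_i),\qquad\eta_i(x)=\eta\Big(\frac{x-z_i}{\varrho_i}\Big),\qquad e_k(x)=\sum_i\frac{r_i^{2s}}{(\varrho_i+|x-z_i|)^{2s}}.
$$
Since $r_i^{2s}\varrho_i^{-2\gamma}\leq\ell^{2\gamma}r_i^{2a}$, we obtain from \eqref{lattice} and \eqref{conv}
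\begin{equation}\label{ek}
\int_Me_k+\sup_{x\in M^\circ}\int_Me_k(\xi)|\xi-x|^{-2a}\,d\sigma_{\hat h}(\xi)\leq C\ell^{2\gamma}.
\end{equation}
Given $\phi\in\mathcal C^\infty(M)$, define
$$
\zeta=\phi\Big(1-\sum_i\eta_i\Big)\ \hbox{ on }M,\qquad\phi_k=\zeta+\sum_i|h_i'|^a\,\zeta\circ h_i\ \hbox{ on }M^\circ .
$$
The $i$-th term of the last sum is supported in $|x-z_\bi|\leq\ell/4$. Hence $\phi_k$ is a smooth density on $M_k$, $|\phi_k|\leq2\sup|\phi|$, and $\int_{M^\circ}|\phi_k-\phi|=o(1)$. If $\phi\geq0$, then $\phi_k\geq\phi$.

\begin{claim}\label{test}
Uniformly in $\phi$, we have on $M^\circ$
$$
P_k\phi_k=P\zeta+\chi\sum_{h\neq1}|h'|^s(P\zeta)\circ h+O\Big(\int_M|\phi|e_k\Big).
$$
\end{claim}

\begin{proof}
Let $z$ lie outside the half-balls and let $h\in H_i$. If $h$ has length at least two, or if $|z-z_\bi|\geq\ell/2$, then $|h(z)-z_i|\leq\varrho_i/2$. Recall that $\zeta=0$ on $|x-z_i|\leq\varrho_i$. For $\gamma\in\mathbb N$ the claim therefore holds with no error, by locality and conformal covariance.

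Let $\gamma\notin\mathbb N$, and let $Z=U_\zeta$ be the extension of $\zeta$ to $X$. By Proposition \ref{linear},
$$
|Z(z)|\leq Cy^s\int_M|\phi(\xi)|(\varrho_i+|\xi-z_i|)^{-2s}\,d\sigma_{\hat h}(\xi)\quad\hbox{if }|z-z_i|\leq\varrho_i/2 .
$$
Thus the series \eqref{images} converge for this $Z$ as well, $LE_kZ=T_kZ$ on $X_k$, and \eqref{sum2} gives $[T_kZ]_{s+1}\leq C\int|\phi|e_k$. Let $Z_1\in\mathcal Z$ solve $(L+T_k)Z_1=-T_kZ$. Then $U=E_kZ+E_kZ_1$ satisfies $LU=0$ on $X_k$, and $[E_kZ_1]_s\leq C\int|\phi|e_k$.

The functions $Z$ and $Z\circ h_i$ have even expansions as in \eqref{poisson}, and their Dirichlet data add up to $\phi_k$. All other terms of $U$ add up to $O(\rho^s)$. As the series of $F$ is determined locally, $U-U_{\phi_k}=O(\rho^s)$. Since $X_k$ is regular, $U=U_{\phi_k}$. The claim follows by reading off the coefficient of $\rho^s$.
\end{proof}

{\bf Step 2.} An equation on the fixed manifold $M$.

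Extend $u_k$ from $M^\circ$ to a function $\tilde u_k$ on $M$ by
$$
\tilde u_k(h(x))=|h'(x)|^{-a}\chi(x)u_k(x)\quad\hbox{for }x\in O\cap M^\circ,\ h\neq1,
$$
and by zero at the remaining points. For bounded $g$, a change of variables gives
\begin{equation}\label{change}
\int_{D_i}\tilde u_k\,g=\sum_{h\in H_i}\int_{M^\circ}\chi u_k|h'|^s\,g\circ h=\int_{O\setminus D_\bi}\chi\tilde u_k|h_i'|^s\,g\circ h_i .
\end{equation}
By \eqref{sum1}, $\tilde u_k\in L^1$, and we normalize $\int_M\tilde u_k=1$. Pair Claim \ref{test} with $u_k$. By \eqref{change}, the result is the identity of distributions on $M$
\begin{equation}\label{fixed}
P\tilde u_k=\sum_iS_i+\nu_k+f_k,
\end{equation}
where
$$
S_i(\phi)=\int_M\tilde u_kP(\eta_i\phi),\qquad\nu_k(\phi)=\la P_ku_k,\phi_k\ra,\qquad|f_k|\leq Ce_k .
$$
Here $\nu_k$ is a measure, nonnegative in case (a) and nonpositive in case (b).

To estimate $S_i$ we introduce the local averages and norms
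$$
A_i=\ell^{-n}\int_M\tilde u_k\Big(1+\frac{|x-z_i|}{\ell}\Big)^{-2s},\qquad|\phi|_i=\max_{0\leq j\leq n+1}\ \sup_{|x-z_i|\leq2\varrho_i}\varrho_i^j|\nabla^j\phi| .
$$
Note that $\sum_i\ell^nA_i\leq C$. By scaling,
\begin{equation}\label{scaling}
|P(\eta_i\phi)|\leq C|\phi|_i\,g_i,\qquad g_i(x)=\varrho_i^n(\varrho_i+|x-z_i|)^{-2s}.
\end{equation}
Since $\varrho_i^n=4^nr_i^{2s}r_i^{2a}\ell^{-n}$, we have
\begin{equation}\label{gi}
\begin{split}
g_i&\leq Cr_i^{2a}\ell^{-n}\big(1+|x-z_i|/r_i\big)^{-2s}\quad\hbox{outside }D_i,\\
|h_i'|^s\,g_i\circ h_i&=4^nr_i^{2a}\ell^{-n}\big(1+4|x-z_\bi|/\ell\big)^{-2s}.
\end{split}
\end{equation}
Together with \eqref{change}, this shows that
\begin{equation}\label{Si}
|S_i(\phi)|\leq Cm_i|\phi|_i,\qquad m_i:=r_i^{2a}(A_i+A_\bi),\qquad\sum_im_i\leq C .
\end{equation}
Testing \eqref{fixed} with $\phi=1$, we see that the total mass of $\nu_k$ is bounded.\\

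{\bf Step 3.} A subsequence of $\tilde u_k$ converges strongly in $L^1(M)$.

Apply $\cG$ to \eqref{fixed}. For almost every $x\in M^\circ$,
\begin{equation}\label{rep}
u_k(x)=\cG(\Pi\tilde u_k+\nu_k+f_k)(x)+\sum_iS_i(\cG(x,\cdot)).
\end{equation}
As $|x-z_i|\geq r_i$ and $\varrho_i/r_i\leq4r/\ell$, \eqref{green} and \eqref{Si} give
$$
S_i(\cG(x,\cdot))=S_i(1)\,\cG(x,z_i)+O\Big(\frac r\ell\,m_i|x-z_i|^{-2a}\Big).
$$
So, up to $o(1)$ in $L^1(M^\circ)$, $u_k$ is the image under $\cG$ of a bounded sequence of measures. Since $|\bigcup D_i|=o(1)$, we may assume that $u_k1_{M^\circ}\to u$ in $L^1(M)$. The functions
$$
\hat\sigma_k=\sum_i\big(1+|x-z_i|/r_i\big)^{-2s}
$$
are uniformly bounded and tend to zero in $L^1$. By \eqref{change} and \eqref{sum1}, it follows that $\int_{\bigcup D_i}\tilde u_k\leq C\int_{M^\circ}u_k\hat\sigma_k=o(1)$. Therefore $\tilde u_k\to u$ in $L^1(M)$, with $u\geq0$ and $\int u=1$.\\

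{\bf Step 4.} The distributions $\sum_iS_i$ converge to $Wu$.

Fix $\phi$. By \eqref{Si}, $\sum S_i(\phi)=\sum\phi(z_i)\int_M\tilde u_kP\eta_i+o(1)$. By \eqref{scaling} and \eqref{gi}, the integrals over $M\setminus D_i$ contribute at most $C\int\tilde u_k\hat\sigma_k=o(1)$. On $D_i$ we have $P\eta_i=(-\Delta)^\gamma\eta_i+O(\varrho_i^n)$, and
$$
|h_i'|^s\big((-\Delta)^\gamma\eta_i\big)\circ h_i=\frac{r_i^{2a}}{\ell^n}\,\Theta\Big(\frac{x-z_\bi}{\ell}\Big),\qquad\Theta(x)=\frac{4^{-2\gamma}}{|x|^{2s}}\big((-\Delta)^\gamma\eta\big)\Big(\frac{x}{4|x|^2}\Big).
$$
We have $|\Theta|\leq C(1+|x|)^{-2s}$, and the substitution $w=x/(4|x|^2)$ gives
$$
\int_{\R^n}\Theta=\int_{\R^n}|w|^{-2a}(-\Delta)^\gamma\eta\,dw=\kappa .
$$
Now use \eqref{change}. Adding the missing discs $D_\bi$ costs at most $C\int_{\bigcup D_i}\tilde u_k$, so
$$
\sum_iS_i(\phi)=\int_O\chi\tilde u_k\,Y_k+o(1),\qquad Y_k(x)=\sum_i\phi(z_i)\frac{r_i^{2a}}{\ell^n}\,\Theta\Big(\frac{x-z_\bi}{\ell}\Big).
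$$
The functions $Y_k$ are uniformly bounded. The point $(z_i,z_\bi)$ lies within $C/k$ of $(\alpha/k,\beta/k)$, and $\ell^n=k^{-2n}$. Thus, for $\psi\in\mathcal C_c(\R^n)$, the choice \eqref{radii} produces a Riemann sum:
$$
\int Y_k\psi=\sum_i\kappa r_i^{2a}\phi(z_i)\psi(z_\bi)+o(1)\longrightarrow\iint W(x,x')\phi(x)\psi(x')\,dx\,dx' .
$$
Hence $Y_k\to W\phi$ weakly-$*$ in $L^\infty$. By Step 3, $\sum S_i(\phi)\to\la u,W\phi\ra$.

We conclude from \eqref{fixed} and \eqref{ek} that
\begin{equation}\label{limit}
(P-W)u=\lim\nu_k .
\end{equation}
In case (a) the right side is nonnegative, and we have reached a contradiction.\\

{\bf Step 5.} In case (b), $u_k$ is uniformly bounded on $M^\circ$.

Now $\nu_k\leq0$ has bounded mass and $\cG(x,\xi)\geq-C$, so $\cG\nu_k\leq C$. From \eqref{rep}, \eqref{ek} and \eqref{Si},
\begin{equation}\label{pointwise}
u_k(x)\leq C+C\sum_im_i|x-z_i|^{-2a}\quad\hbox{a.e. on }M^\circ .
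\end{equation}
Let $A=1+\max A_i$. By \eqref{lattice}, $u_k\leq CA$ on $M^\circ$, so it is enough to bound $A$. By \eqref{change} and \eqref{q},
$$
\int_{D_i}\tilde u_k\leq CAr^n+q\max_j\int_{D_j}\tilde u_k ,
$$
whence $\int_{D_i}\tilde u_k\leq CAr^n$. So the discs contribute at most $CA(r/\ell)^n$ to each $A_j$. On $M^\circ$ we use \eqref{pointwise} and \eqref{conv}, and get
$$
A_j\leq C+o(1)A+C\sum_i\ell^n(A_i+A_\bi)(\ell+|z_i-z_j|)^{-2a}.
$$
Split the sum according to whether $|z_i-z_j|\leq\vartheta$ or not, where $\vartheta\geq\ell$. This gives
$$
A\leq C+o(1)A+C\vartheta^{2\gamma}A+C\vartheta^{-2a}.
$$
For a small fixed $\vartheta$ we obtain $A\leq C$.

It follows that $u\in L^\infty$ and $u_k^p1_{M^\circ}\to u^p$ in $L^1$. Since $\lambda_k\int_{M^\circ}u_k^p\leq|\nu_k(1)|\leq C$, we may assume that $\lambda_k\to\lambda\geq0$. Then
$$
\nu_k(\phi)=-\lambda_k\int_{M^\circ}u_k^p\phi_k\longrightarrow-\lambda\int_Mu^p\phi .
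$$
By \eqref{limit}, $(P-W)u=-\lambda u^p$, and $u\in H^\gamma$ by ellipticity. This contradicts Definition \ref{obstructed}: part (b) if $\lambda>0$, and part (a) if $\lambda=0$.
\end{proof}

\section{Proof of the main Results}

We first combine the two previous sections.

\begin{proposition}\label{combined}
Let $X$ be regular, let $P$ violate the minimum principle, and let $\varepsilon>0$. By attaching handles to $X$ one obtains a convex cocompact manifold $X'$ with connected conformal infinity which satisfies {\rm(2)}, {\rm(3)} and
$$
\delta(X)\leq\delta(X')<\max\{\delta(X),n/2\}+\varepsilon .
$$
If $\gamma\notin\mathbb N$, then $X'$ is regular.
\end{proposition}

\begin{proof}
Cover $M$ by finitely many small round discs, remove from each the closures of the preceding ones, and lift the pieces to $\Omega\cap\R^n$. This gives an open set $O$ which maps injectively onto a subset of $M$ of full measure. Take $W$ from Proposition \ref{model}. After shrinking $O$, applying a similarity of $\R^n$ and changing $\hat h$ conformally, we are in the setting of section 3.

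Let $X'=X_k$ with $k$ large. Any two components of $M$ are joined by a handle, so $M_k$ is connected. The rest follows from Proposition \ref{homog} and Lemmas \ref{reduction}, \ref{schottky} and \ref{imagelemma}.
\end{proof}

{\bf Proof of Theorem \ref{second}.} We have $\delta(X_0)\geq s$. By Lemma \ref{cover} below, some finite cover of $X_0$ either is regular and violates the minimum principle, or is not regular. In the second case Lemma \ref{pole} brings us to the first by attaching handles, and by Lemma \ref{schottky} this increases $\delta$ as little as we wish. Finite covers do not change $\delta$. Now apply Proposition \ref{combined}. The statement on perturbations is Lemma \ref{stable}. \qed

\vskip 0.1in
{\bf Proof of Theorem \ref{main}.} Let $\gamma<1$. Since $1<s<n$, Lemma \ref{dense} provides $X_0$ with $s<\delta(X_0)<s+\varepsilon/2$. We apply Theorem \ref{second} with $\varepsilon/2$.

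Let $\gamma>1$, and take $X=\HH^{n+1}$. On the round sphere, $P$ acts on harmonics of degree $j$ by $\mu_j=\Gamma(j+s)/\Gamma(j+a)$, see \cite{Br}. Let $t$ be a coordinate function, and let $x_0$ be the point where $t=1$. The function
$$
v=(1-t)^2=\frac{n+2}{n+1}-2t+\Big(t^2-\frac1{n+1}\Big)
$$
satisfies
$$
Pv(x_0)=\frac{n+2}{n+1}\mu_0-2\mu_1+\frac n{n+1}\mu_2=\frac{4\gamma(\gamma-1)}{a(a+1)}\,\mu_0>0 .
$$
So Proposition \ref{combined} applies. We may assume $\varepsilon<\gamma$. Then the resulting Schottky manifold has $\delta<s$, and it is regular for integer $\gamma$ as well. \qed

\vskip 0.1in
In the remaining lemmas $\gamma\in(0,1)$, so that $d_\gamma<0$.

\begin{lemma}\label{cover}
Suppose that $\delta(X)\geq s$ and that all finite covers of $X$ are regular. Then the operator of one of them violates the minimum principle.
\end{lemma}

\begin{proof}
Assume the contrary. As $X$ is regular, $\delta(X)>s$. The group $\Gamma$ is finitely generated and linear. By Malcev's theorem there are normal subgroups $\Gamma=\Gamma_0\supset\Gamma_1\supset\cdots$ of finite index with trivial intersection.

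Let $B^+$ be a small half-ball centered on $\Omega$ whose closure embeds in $\overline X$, and take $\hat h=|dx|^2$ on its flat face. Let $f\geq0$, $f\not\equiv0$, be smooth and supported in this face. Let $\chi$ be supported in $B^+$ and equal to $1$ near $\supp f$, and put $R=-[L,\chi]U_f^0$. Regard $B^+$ as a subset of the cover given by $\Gamma_j$. The extension of $f$ to this cover is $\chi U^0_f+Z_j$, where $LZ_j=R$ and $[Z_j]_s<\infty$. We lift $Z_j$ and $\rho$ to $\HH^{n+1}\cup\Omega$.

Choose a compact set $K_0\subset\HH^{n+1}\cup\Omega$ whose $\Gamma$-translates cover this space. Choose a connected, relatively compact neighborhood $\mathcal U$ of $K_0$, and $g_1,\dots,g_N\in\Gamma$ with $\mathcal U\subset\bigcup g_lK_0$. Let $D\subset\mathcal U\cap\Omega$ be a closed disc which misses all translates of $\overline{B^+}$.

\begin{claim}\label{observe}
If $Z=O(\rho^s)$ on $\mathcal U$ and $LZ=0$ near $D$, then
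$$
\sup_{K_0}|\rho^{-s}Z|\leq\frac1{2N}\sup_{\mathcal U}|\rho^{-s}Z|+C\int_D|\rho^{-s}Z|+C\sup_{\mathcal U}|\rho^{-s-1}LZ| .
$$
\end{claim}

\begin{proof}
Subtract from $Z$ the $L^2$ solution of $LZ'=1_{\mathcal U}LZ$ on $\HH^{n+1}$. By Proposition \ref{linear}(i), this reduces the claim to the case $LZ=0$. If it failed in that case, there would be solutions with $\sup_{K_0}|\rho^{-s}Z|=1$, $\sup_{\mathcal U}|\rho^{-s}Z|\leq2N$ and $\int_D|\rho^{-s}Z|\to0$. By Lemma \ref{local}, a subsequence converges to a nonzero solution with $\rho^{-s}Z=0$ on $D$. The same lemma says that this is impossible.
\end{proof}

The number $\mu_j(g)=\sup_{gK_0}|\rho^{-s}Z_j|$ depends only on the class of $g$ in $\Gamma/\Gamma_j$. Apply Claim \ref{observe} to $Z_j\circ g$ and sum over these classes. The first terms on the right add up to at most $\frac12\sum\mu_j(g)$. The last term is at most $C[R]_{s+1}$, and it is nonzero for at most $\#\{g\in\Gamma:g\,\mathcal U\cap B^+\neq\emptyset\}$ classes.

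For the middle term, note that $f$ vanishes on the image of $gD$ in the cover. The minimum principle therefore gives $\rho^{-s}Z_j\geq0$ on $gD$. Moreover $\sum_gZ_j\circ g=Z_0$, because $X$ is regular. So the middle terms add up to $C\int_D\rho^{-s}Z_0$. Altogether,
$$
\sum_{g\in\Gamma/\Gamma_j}\mu_j(g)\leq C\quad\hbox{for all }j .
$$

A subsequence of $Z_j$ thus converges locally uniformly in $\HH^{n+1}$ to some $Z$. Since $\bigcap\Gamma_j=\{1\}$, we have
$$
LZ=R\ \hbox{ on }\HH^{n+1},\qquad\sum_{g\in\Gamma}\sup_{gK_0}|\rho^{-s}Z|\leq C .
$$
In particular $Z\in L^2(\HH^{n+1})$, and therefore $Z=(1-\chi)U_f^0$. For $o\in K_0\cap\HH^{n+1}$ it follows that $\sum_gU_f^0(go)<\infty$. But $\mathcal P_\xi(z)\geq\mathcal P_\xi(o)e^{-s\dist(o,z)}$ and $f\geq0$. So the Poincar\'e series converges at $s$, which contradicts $\delta(X)>s$.
\end{proof}

\begin{lemma}\label{pole}
Suppose that $X$ is not regular. For a suitable $W$ and all large $k$, the manifold $X_k$ is regular and $P_k$ violates the minimum principle.
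\end{lemma}

\begin{proof}
For $\Phi,\Psi\in\mathcal E=\ker_{L^2}L$, write $\varphi,\psi$ for the boundary values of $\rho^{-s}\Phi,\rho^{-s}\Psi$. By Proposition \ref{linear}(i) and Lemma \ref{local}, $\psi$ is smooth, and it vanishes on no open set unless $\Psi=0$. Take a small disc $O$ and $\omega\in\mathcal C_c(O)$ with $\omega\geq0$, $\omega\not\equiv0$. Define $W$ by $W(x,x')^p=\omega(x)\omega(x')e^{-|x-x'|^2}$. The Gaussian has positive Fourier transform, so
$$
B(\Phi,\Psi)=\Big(\iint W^p\Big)^{-1}\iint W(x,x')^p\varphi(x)\psi(x')\,dx\,dx'
$$
is a scalar product on $\mathcal E$.

If a cutoff $\chi_1$ in a chart equals $1$ near $\supp f$, then Green's formula on $\{y>t\}$, with $t\to0$, gives
\begin{equation}\label{greenformula}
\la[L,\chi_1]U_f^0,\Psi\ra=(a-s)\int f\psi=-2\gamma\int f\psi .
\end{equation}
In particular $\la[L,\chi]\mathcal P_\xi,\Psi\ra=-2\gamma b\,\psi(\xi)$ for $\xi$ near $K$. By Lemma \ref{schottky}, near $\supp\nabla\chi$ we have
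$$
\sum_{h\neq1}\Phi\circ h=\sum_ir_i^{2s}\varphi(z_i)\mathcal P_{z_\bi}+o(\varepsilon_k)y^s .
$$
The remainder is annihilated by $L$, so its gradient obeys the same bound. Since $r_i^{2s}=(r_i^{2a})^p$, \eqref{radii} yields
$$
\varepsilon_k^{-1}\la T_k\Phi,\Psi\ra\longrightarrow-2\gamma b\,B(\Phi,\Psi).
$$

Now fix $R\in\mathcal R$ and suppose that $(L+T_k)Z_k=\varepsilon_kR$. Write $Z_k=\Phi_k+Z_k'$ with $\Phi_k\in\mathcal E$ and $Z_k'\perp\mathcal E$. Then $\|Z_k'\|\leq C\varepsilon_k(\|\Phi_k\|+[R]_{s+1})$. Pairing the equation with $\Psi\in\mathcal E$,
\begin{equation}\label{reduced}
-2\gamma b\,B(\Phi_k,\Psi)=\la R,\Psi\ra+o(1)\big(\|\Phi_k\|+[R]_{s+1}\big)\|\Psi\| .
\end{equation}
For $R=0$ this shows that $L+T_k$ is injective. It has index zero, so it is onto, and $X_k$ is regular by Lemma \ref{imagelemma}.

Let $\{\Psi_j\}$ be a $B$-orthonormal basis of $\mathcal E$, and choose $x_0\notin\overline O$ with $\sum\psi_j(x_0)^2>0$. We may take $\hat h$ flat near $x_0$. Choose a smooth $f\geq0$, $f\not\equiv0$, with $x_0\notin\supp f$, supported so close to $x_0$ that $\sum_j\psi_j(x_0)\int f\psi_j>0$. Take $\chi_1$ as above, with support disjoint from that of $\chi$, and $R=-[L,\chi_1]U_f^0$. By \eqref{greenformula} and \eqref{reduced},
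$$
Z_k\longrightarrow-\frac1b\sum_j\Psi_j\int f\psi_j\quad\hbox{in }\mathcal Z .
$$
The extension of $f$ to $X_k$ is $\chi_1U_f^0+\varepsilon_k^{-1}E_kZ_k$. Therefore
$$
\varepsilon_kP_kf(x_0)\longrightarrow-\frac{d_\gamma}b\sum_j\psi_j(x_0)\int f\psi_j>0,
$$
while $f(x_0)=0$.
\end{proof}

\begin{lemma}\label{stable}
Let $(X,g^+)$ satisfy {\rm(1)--(3)}. Let $g_j^+$ be asymptotically hyperbolic metrics with $\trace h^{(1)}=0$ and $\rho^2g_j^+\to\rho^2g^+$ in $\mathcal C^\infty(\overline X)$. Then $g_j^+$ satisfies {\rm(1)--(3)} for large $j$.
\end{lemma}

\begin{proof}
Choose $\hat h$ with $Q_\gamma<0$. After pulling back by diffeomorphisms which tend to the identity, all $g_j^+$ are in normal form with respect to the same $\rho$ on a fixed collar. The operators $L_j$ converge to $L$ in norm as maps $H^2(X)\to L^2(X)$. So they are uniformly invertible, and (1) holds.

The trace condition gives $L_j\rho^a=V_j\rho^{a+2}$, with $V_j\to V$ in $\mathcal C^\infty(\overline X)$. Write the extensions of the constant $1$ as $\rho^a+Z_j$ and $\rho^a+Z$. Then
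$$
L_j(Z_j-Z)=(V-V_j)\rho^{a+2}+(L-L_j)Z=o(1)\rho^{a+2}.
$$
Here $a+2>s$, and the barrier argument for Proposition \ref{linear}(i) is uniform in $j$. So $[Z_j-Z]_s\to0$. Thus the fractional curvatures converge uniformly, and (2) holds. Integrating \eqref{yamabe} then excludes nonzero solutions $u\geq0$ with $c\geq0$.

By \cite{C-G}, the substitution $U=\rho^aw$ turns $L_jU=0$ into the Euler-Lagrange equation of
$$
q_j(w)=\int_X\rho^{1-2\gamma}\big(|\nabla w|^2_{\bar g_j}+V_jw^2\big)\,dv_{\bar g_j},\qquad\bar g_j=\rho^2g_j^+ .
$$
Moreover $\la P_jf,f\ra=-\frac{d_\gamma}{2\gamma}q_j(w)$ for the solution $w$ with trace $f$. The forms $q_j$ converge in norm on $W^{1,2}(X,\rho^{1-2\gamma})$, whose trace space is $H^\gamma(M)$. By (1), the limit form is invertible on the functions of trace zero. Hence the forms of $P_j$ converge to that of $P$ in norm on $H^\gamma(M)$. As in Step 4 of Proposition \ref{model}, nonzero solutions $u_j\geq0$ with $c_j<0$ would now give a nonzero solution $u\geq0$ for $g^+$. This proves (3).
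\end{proof}

\section{Appendix}

We prove here the two auxiliary facts used in section 4. The first is a standard regularity and unique continuation statement.

\begin{lemma}\label{local}
Let $\mathcal U$ be a connected, relatively open subset of the closed half-space. Suppose that $LZ=0$ and $|Z|\leq y^s$ in $\mathcal U\cap\{y>0\}$. Then $V=y^{-s}Z$ extends to a function which is real analytic and even in $y$, and its derivatives are locally bounded independently of $Z$. If $V$ vanishes on a nonempty open subset of $\mathcal U\cap\R^n$, then $Z=0$.
\end{lemma}

\begin{proof}
The kernel of $L^{-1}$ on $\HH^{n+1}$ is a constant multiple of
$$
\vartheta^s\,{}_2F_1\Big(\frac s2,\frac{s+1}2;\gamma+1;\vartheta^2\Big),\qquad\vartheta=\frac{2yy'}{|x-x'|^2+y^2+y'^2}.
$$
Let $\chi$ be a cutoff in $\mathcal U$ equal to $1$ near a given boundary point. Then $\chi Z\in L^2$ and $[L,\chi]Z=O(y^{s+1})$, so $\chi Z=L^{-1}[L,\chi]Z$. The first assertion follows from the form of the kernel.

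The equation for $V$ is $V_{yy}+(1+2\gamma)V_y/y+\Delta_xV=0$. For $V=\sum V_m(x)y^{2m}$ it reads $4m(m+\gamma)V_m=-\Delta_xV_{m-1}$. This gives the second assertion.
\end{proof}

The second fact supplies the manifolds $X_0$. Related density results, for free and surface groups, are proved in \cite{C-L-W-Y}.

\begin{lemma}\label{dense}
The numbers $\delta(X)$, for convex cocompact hyperbolic manifolds $X^{n+1}$, are dense in $(1,n)$.
\end{lemma}

\begin{proof}
Fix an integer $m$ with $2\leq m\leq n$. A convex cocompact group acting on $\HH^{m+1}$ extends to $\HH^{n+1}$ with the same $\delta$. By Sullivan's formula, it suffices to show that the numbers $\lambda_1(\Gamma)=\lambda_1(\Gamma\backslash\HH^{m+1})$ are dense in $(0,m-1)$.

Take a torsion-free cocompact arithmetic lattice of simplest type acting on $\HH^{m+1}$. Its rational hyperplanes are dense and have cocompact stabilizers, see \cite{B-H-W}. By compactness, there are finitely many orbits of such hyperplanes such that every geodesic crosses one of their members transversally. Stabilizers of hyperplanes are separable \cite{Lo,B-H-W}. So, given $R>0$, there is a normal subgroup $\Gamma_0$ of finite index under which this family splits into orbits $\mathcal H_1,\dots,\mathcal H_N$, where distinct members of one orbit are more than $2R$ apart.

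Define $\Gamma_j=\Gamma_{j-1}\cap\Stab(C_j)$. Here $C_j$ is a component of the complement of $\bigcup\mathcal H_j$, chosen so that $\lambda_1(\Gamma_j)$ is within $R^{-2}$ of the infimum over all components. The stabilizer of $C_j$ in $\Gamma_0$ acts cocompactly on the convex set $\overline{C_j}$. Thus $\Gamma_j$ is a finite intersection of quasiconvex subgroups, and is convex cocompact. The axis of a nontrivial element of $\Gamma_N$ would lie in every $\overline{C_j}$, so $\Gamma_N$ is trivial.

On $\Gamma_{j-1}\backslash\HH^{m+1}$, let $\theta=\frac\pi{2R}\min\{R,\dist(\cdot,\bigcup\mathcal H_j)\}$. For compactly supported $\phi$,
$$
\int|\nabla\phi|^2\geq\int|\nabla(\phi\cos\theta)|^2+\int|\nabla(\phi\sin\theta)|^2-\frac{\pi^2}{4R^2}\int\phi^2 .
$$
Each component of $\{\cos\theta>0\}$ embeds in the quotient of $\HH^{m+1}$ by a group which preserves a hyperplane. Such a group has $\lambda_1\geq m-1$. Each component of $\{\sin\theta>0\}$ embeds in the quotient by one of the groups $\Gamma_{j-1}\cap\Stab(C)$. Hence the nondecreasing numbers $\min\{m-1,\lambda_1(\Gamma_j)\}$ go from $0$ to $m-1$ in steps of size at most $4R^{-2}$. Since $R$ is arbitrary, the lemma follows.
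\end{proof}

\end{document}
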